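\documentclass[12pt,reqno,a4paper]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\din}{d^{in}}
\newcommand{\dout}{d^{out}}

\title{Packing arborescences without losing arc-connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much arc-connectivity is lost when arborescences are removed from a digraph. We show that every $k$-arc-strong digraph with $m$ arcs has a strongly connected spanning subdigraph, and hence an out-arborescence and an in-arborescence with any given roots, whose removal leaves arc-connectivity $k-O(\log^5 m)$. The previous bound for this problem of Thomassen was about $k/3$. More strongly, for $k\geq C\log^4 m$, the arcs can be partitioned into $\Omega(k/\log^4 m)$ strongly connected spanning subdigraphs so that removing any $j$ of them costs $O(j\log^5 m)$. We also give applications to mixed packings of arborescences and to dijoins.
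\end{abstract}

\section{Introduction and main result}

Packing theorems tell us how many disjoint copies of a structure fit into a graph or digraph. For spanning trees, the answer is due to Tutte~\cite{Tutte} and Nash-Williams~\cite{NW}. For arborescences, it is due to Edmonds~\cite{Edmonds} when the roots are prescribed and to Frank~\cite{Frank} when they are free. These min-max relations are also the starting point for exact results on random structures: see Gao, P\'erez-Gim\'enez and Sato~\cite{GPS} for spanning trees in random graphs, and Hoppen, Parente and Sato~\cite{HPS} for arborescences in random digraphs.

A digraph is \emph{$k$-arc-strong} if at least $k$ arcs enter every non-empty proper subset of its vertices. An \emph{out-arborescence} is a spanning tree whose arcs point away from its root, and an \emph{in-arborescence} is one whose arcs point towards its root. We use Edmonds's theorem in the following form.

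\begin{theorem}[Edmonds~\cite{Edmonds}]\label{thm:edmonds}
A $k$-arc-strong digraph contains $k$ arc-disjoint out-arborescences with arbitrarily prescribed roots.
\end{theorem}

In particular, one can remove an out-arborescence rooted at $r$ and keep $k-1$ arc-disjoint paths from $r$ to each vertex. Nothing is guaranteed about paths back to $r$. Indeed, the conditions in~\cite{Edmonds,Frank,HPS} involve in-degrees only, and no such min-max relation is expected once both directions matter: deciding whether a digraph has an out-arborescence and an in-arborescence that are arc-disjoint is NP-complete (see~\cite{BJLW}).

In 1989, Thomassen~\cite{Thomassen} conjectured that, from any digraph of large enough arc-connectivity, one can remove an out-arborescence with a given root and keep any prescribed arc-connectivity. This was settled very recently.

\begin{theorem}[Bang-Jensen, Jian, Lu and Wang~\cite{BJLW}]\label{thm:bjlw}
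For positive integers $p$ and $q$, every $(p+q+\max\{p,q\})$-arc-strong digraph contains $p$ out-arborescences and $q$ in-arborescences with prescribed roots, all pairwise arc-disjoint. Consequently, every $(3k+2)$-arc-strong digraph has an out-arborescence with any given root whose removal leaves a $k$-arc-strong digraph.
\end{theorem}

Here the removal of a single arborescence may cost two thirds of the connectivity. For graphs, much more is known. Pritchard~\cite{Pritchard} conjectured that every $k$-edge-connected graph has a spanning tree whose removal costs only $o(k)$. Klein, Olver and Yeoh~\cite{KOY} proved this with a loss of $O(k/\sqrt{\log k})$. As they point out, a loss of $O(1)$ follows from the strong thin tree theorem announced in~\cite{OpenAI}.

Our main result shows that, in digraphs, the loss is at most polylogarithmic in the number of arcs, however large $k$ is. It also shows that the entire digraph decomposes into pieces that are this cheap to remove.

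\begin{theorem}\label{thm:main}
Let $D$ be a $k$-arc-strong digraph with $m$ arcs and at least two vertices. Put $L=\log_2(m+1)+1$ and suppose that $k\geq 1200L^4$. Then the arcs of $D$ can be partitioned into
\[
t=\left\lfloor \frac{k}{1200L^4}\right\rfloor
\]
strongly connected spanning subdigraphs such that, for every $j$, removing any $j$ of them leaves a $(k-33600L^5j)$-arc-strong digraph.
\end{theorem}

A \emph{dicut} is the set of arcs entering a non-empty proper vertex set that no arc leaves. A \emph{dijoin} is a set of arcs that intersects every dicut.

\begin{corollary}\label{cor:main}
There is an absolute constant $C$ such that the following holds for every integer $k\geq1$ and every digraph $D$ with at least two vertices and $m\geq2$ arcs.
\begin{itemize}
\item[(a)] If $D$ is $k$-arc-strong, then it has a strongly connected spanning subdigraph whose removal leaves a $(k-C\log^5m)$-arc-strong digraph. In particular, the same holds for an out-arborescence, or an in-arborescence, with any given root.
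\item[(b)] If $D$ is $k$-arc-strong and $p+Cq\log^5m\leq k$, then $D$ contains $p$ out-arborescences and $q$ in-arborescences with prescribed roots, all pairwise arc-disjoint.
\item[(c)] If a set $F$ of arcs has at least $k$ arcs in every dicut, then $F$ contains a dijoin $J$ such that $F\setminus J$ has at least $k-C\log^5m$ arcs in every dicut.
\end{itemize}
\end{corollary}

For a simple digraph on $n$ vertices, the loss in (a) is $O(\log^5 n)$. Part (b) says that making room for one in-arborescence costs only $O(\log^5 m)$ of the $k$ out-arborescences in Theorem~\ref{thm:edmonds}, while Theorem~\ref{thm:bjlw} gives up half of them. In (c), the loss can be taken to be one if $F$ is the set of all arcs (see Abdi, Cornu\'ejols and Zlatin~\cite{ACZ}), but not for general $F$, by an example of Schrijver~\cite{Schrijver}.

We do not remove the dependence on $m$. Theorem~\ref{thm:bjlw} remains the better result when $k$ is small compared with $\log^5m$, and we do not know whether the loss in (a) can be made constant. We have not tried to optimise the exponent or the constants.

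One difference from the undirected case is that there are no thin arborescences. In Proposition~\ref{prop:thin} we give $k$-arc-strong digraphs in which every out-arborescence with a given root contains almost all arcs leaving some vertex set. The example also shows that arcs cannot be sampled independently, since a cut may be crossed only by long paths that must be kept or discarded as a whole.

We therefore group the arcs into bundles and colour the bundles at random. The bundles come from the following constructive characterisation. To \emph{pinch} a set of arcs is to subdivide each of them and identify the new vertices.

\begin{theorem}[Mader~\cite{Mader82}]\label{thm:mader}
Every $k$-arc-strong digraph can be obtained from a single vertex by repeatedly adding an arc (possibly a loop) between existing vertices or pinching $k$ distinct arcs.
\end{theorem}

This theorem partitions the arcs into trails that certify the connectivity of $D$. We take these trails apart recursively, so that each piece of the certificate depends on only $O(L)$ bundles, except where it crosses highly connected Eulerian auxiliary digraphs. There we use the cut-counting bound of Karger and Stein~\cite{KS}, in the same way as it is used in Karger's sampling theorem for graphs~\cite{Karger}. An early result in the direction of ours is Mader's theorem~\cite{Mader81} that a single path with given ends can be removed at a cost of one.

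\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:def} contains the definitions. In Section~\ref{sec:prop} we state the probabilistic tools (Section~\ref{ssec:tools}), decompose trails (Section~\ref{ssec:trails}), construct the bundles (Section~\ref{ssec:cores}), and prove their two main properties (Sections~\ref{ssec:descend} and~\ref{ssec:threat}). In Section~\ref{sec:main} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} and give the example mentioned above.

\section{Definitions and notation}\label{sec:def}

Digraphs are finite and may have loops and parallel arcs. We write $[n]=\{1,\dots,n\}$.

\begin{definition}[Cuts]
For a digraph $D=(V,A)$ and $X\subseteq V$, let $\din_D(X)$ and $\dout_D(X)$ be the numbers of arcs entering and leaving $X$. For real $x$, the digraph is \emph{$x$-arc-strong} if $\din_D(X)\geq x$ whenever $\emptyset\neq X\subsetneq V$. It is \emph{Eulerian} if $\din_D(X)=\dout_D(X)$ for all $X$; we do not require it to be connected.
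\end{definition}

\begin{definition}[Trails]
A \emph{trail} of \emph{length} $r\geq0$ is a sequence $x_0a_1x_1\dots a_rx_r$, where the $a_i$ are distinct arcs and $a_i$ goes from $x_{i-1}$ to $x_i$. The indices $0,\dots,r$ are its \emph{positions}, and $x_i$ \emph{occurs} at position $i$. The positions $1,\dots,r-1$ are \emph{inner}. The trail is \emph{closed} if $x_0=x_r$ and \emph{trivial} if $r=0$. A \emph{subtrail} is given by an interval of positions. Two trails \emph{meet} if they share an arc.
\end{definition}

A closed trail always keeps its first position: we never rotate it, and its subtrails do not wrap around.

\begin{definition}[Blocks and spines]
A \emph{block decomposition} of a trail $T$ is a partition of its positions into intervals, each of which is a closed, possibly trivial, subtrail. These subtrails are the \emph{blocks}. The arcs joining consecutive blocks form a trail with the same ends as $T$, called the \emph{spine}.
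\end{definition}

Until the proof of Theorem~\ref{thm:main} is complete, $D=(V,A)$, $k$, $m$, $L$ and $t$ are as in that theorem, and $n=|V|$. Note that $L\geq2$ and $n,k,t\leq m<2^L$. We put
\[
\theta=\frac{k}{24L^3},
\]
so that
\begin{equation}\label{eq:param}
\frac{\theta}{t}\geq 50L
\qquad\text{and}\qquad
1200L^4\leq\frac kt\leq2400L^4 .
\end{equation}

\section{Properties of $k$-arc-strong digraphs}\label{sec:prop}

\subsection{Concentration and cut counting}\label{ssec:tools}

We use two standard results.

\begin{theorem}[Chernoff's bound, see~\cite{DP}]\label{thm:chernoff}
Let $Z$ be a sum of independent random variables with values in $[0,w]$, and suppose that $\mathbb E Z\leq\mu$. Then $\Pr(Z\geq2\mu)\leq e^{-\mu/(3w)}$.
\end{theorem}

\begin{theorem}[Karger and Stein~\cite{KS}]\label{thm:count}
Let $G$ be a multigraph on $N\geq2$ vertices with edge-connectivity $c>0$, and let $i$ be a positive integer. Then at most $N^{2i}$ bipartitions of its vertex set are crossed by at most $ic$ edges.
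\end{theorem}

\subsection{Trails and their decompositions}\label{ssec:trails}

\begin{lemma}\label{lem:routes}
We can identify $V$ with $[n]$ and partition $A$ into non-trivial trails, called \emph{Mader trails}, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Both ends of a Mader trail are smaller than every vertex at an inner position of it.
\item For each $v\geq2$, there are $k$ arc-disjoint subtrails of Mader trails that start at vertices smaller than $v$ and end at inner occurrences of $v$. We call them the \emph{in-routes} of $v$.
\item For each $v\geq2$, there are $k$ arc-disjoint subtrails of Mader trails that start at inner occurrences of $v$ and end at vertices smaller than $v$. We call them the \emph{out-routes} of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Build $D$ as in Theorem~\ref{thm:mader} and number the vertices in order of creation. Each added arc is turned into a trail by the later pinchings. These trails partition $A$ and satisfy (i). Just after $v$ is created, it has $k$ entering arcs and $k$ leaving arcs, all of whose other ends are smaller than $v$. The later pinchings turn these arcs into the subtrails in (ii) and (iii).
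\end{proof}

A Mader trail may visit a vertex many times. The next lemma gathers these visits into few blocks, for all vertices at once.

\begin{lemma}\label{lem:blocks}
Every trail of length at most $m$ has a block decomposition in which each vertex occurs in at most $2L$ blocks.
\end{lemma}

\begin{proof}
Choose a longest closed subtrail as a block. Continue recursively with the positions before it and with the positions after it.

Let $B_1,\dots,B_s$ be the blocks in which a vertex $v$ occurs, in their order along the trail, and let $|B|$ be the number of positions in a block $B$. Fix $i,j$ with $j\geq i+2$. Among all blocks from $B_i$ to $B_j$ inclusive, whether or not they contain $v$, let $B$ be the one chosen first. When $B$ was chosen, the closed subtrail from an occurrence of $v$ in $B_i$ to one in $B_j$ was available. Hence $|B|$ exceeds the number of positions strictly between $B_i$ and $B_j$. So $B$ is $B_i$ or $B_j$, and
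\[
\sum_{h=i}^{j}|B_h|>2\sum_{h=i+1}^{j-1}|B_h| .
\]
Iterating this inequality gives $m+1\geq2^{\lfloor(s-1)/2\rfloor}$, and so $s\leq 2\log_2(m+1)+2=2L$.
\end{proof}

\begin{lemma}\label{lem:spine}
Every trail $T$ in $D$ of length $r\geq1$ has a block decomposition such that
\begin{enumerate}[label=(\roman*)]
\item each vertex occurs in at most $6L$ blocks;
\item each block has length at most $r/2$;
\item the spine passes through the smallest vertex of $T$;
\item if an end of $T$ is a vertex that occurs at no inner position, then the block at that end is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Mark the arc $a_{\lceil r/2\rceil}$ and an arc of $T$ incident with its smallest vertex. Removing the marked arcs leaves at most three subtrails, each of length at most $r/2$. Apply Lemma~\ref{lem:blocks} to each of them. The marked arcs belong to the spine, and (i)--(iii) follow. The two end positions of $T$ lie in different subtrails. Thus an end vertex as in (iv) occurs only once in its subtrail, and its block is trivial.
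\end{proof}

To \emph{decompose} a trail will mean to apply Lemma~\ref{lem:spine} to it.

\subsection{Cores and bundles}\label{ssec:cores}

We now describe a deterministic procedure that partitions $V$ into \emph{cores} and $A$ into spines. It maintains a \emph{pool} of closed subtrails of Mader trails. Every closed trail that is in the pool at some time is called a \emph{circuit}; it may be trivial.

\medskip
\noindent\textbf{The initial pool.} Decompose every Mader trail, and call the resulting spines the \emph{main spines}. By Lemma~\ref{lem:routes}(i) and Lemma~\ref{lem:spine}(iv), the first and last blocks are trivial. Put all other blocks in the pool. They have \emph{generation} $0$, and we say that they \emph{hang} on the main spine of their Mader trail. If a circuit hangs on $P$, then its first vertex lies on $P$, and all its vertices are larger than both ends of $P$.

\medskip
\noindent\textbf{The auxiliary digraph.} Let $U\subseteq V$, and let $C$ be a circuit in the current pool that contains a vertex of $U$. Let $y_1,\dots,y_r$ list all occurrences of vertices of $U$ along $C$, including any at its two ends. Cutting $C$ at these positions gives the following subtrails:
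\begin{itemize}
\item the \emph{entry}, from the start of $C$ to $y_1$;
\item the \emph{links}, from $y_i$ to $y_{i+1}$ for $1\leq i<r$;
\item the \emph{exit}, from $y_r$ to the end of $C$.
\end{itemize}
The entry and the exit may be trivial. Let $H_U$ be the digraph on $U$ that has, for each such $C$, an arc $y_iy_{i+1}$ for each link and a \emph{closing arc} $y_ry_1$. This digraph depends on the current pool, and it is always Eulerian.

\medskip
\noindent\textbf{The procedure.} To \emph{treat} a set $U$, form $H_U$ from the current pool and proceed as follows.
\begin{enumerate}
\item If there is $S\subset U$ with $1\leq|S|\leq|U|/2$ and $\din_{H_U}(S)<\theta$, choose one such $S$. First treat $U\setminus S$, and then treat $S$. We call this a \emph{split} with \emph{small side} $S$.
\item Otherwise, declare $U$ a \emph{core} and \emph{process} it. That is, remove from the pool every circuit $C$ that contains a vertex of $U$, and cut it into its entry, links and exit. The non-trivial ones among these are the \emph{pieces} of $C$. Decompose each piece, and put its blocks in the pool, except for those at occurrences of vertices of $U$. The latter blocks are trivial by Lemma~\ref{lem:spine}(iv). If $C$ has generation $g$, then the new circuits have generation $g+1$.
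\end{enumerate}
We run the procedure by treating $V$.

At all times, every arc lies in exactly one spine or circuit of the pool. Moreover, every inner occurrence on a Mader trail of a vertex not yet processed lies in exactly one circuit of the pool, and processed vertices do not occur in the pool. Thus the spines partition $A$ at the end.

Circuits of the same generation are arc-disjoint. By Lemma~\ref{lem:spine}(ii), a circuit of generation $g$ has length at most $m/2^{g+1}$. Hence
\begin{equation}\label{eq:gen}
\text{at most $L$ generations contain non-trivial circuits.}
\end{equation}

For a core $K$, the symbol $H_K$ will always denote the auxiliary digraph formed just before $K$ is processed. Since it is Eulerian and Step~1 did not apply,
\begin{equation}\label{eq:core}
\din_{H_K}(Y)=\dout_{H_K}(Y)\geq\theta\qquad\text{whenever }\emptyset\neq Y\subsetneq K.
\end{equation}
Each arc $e$ of $H_K$ is represented by a trail $T(e)$ of $D$ from its tail to its head. For the arc of a link, $T(e)$ is the spine of that link. For the closing arc of $C$, it is the spine of the exit of $C$ followed by the spine of the entry, or a trivial trail if the exit and entry are trivial. Taken over all cores, the trails $T(e)$ and the main spines partition $A$.

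\begin{definition}[Bundles]\label{def:bundles}
Let $K$ be a core and let $v=\min K$. Consider the circuits of generation $0$ that contain $v$ and are in the pool just before $K$ is processed. For each main spine $P$ on which at least one of them hangs, choose exactly one that hangs on $P$, and say that its closing arc in $H_K$ is \emph{tied} to $P$.

There is one \emph{bundle} for each main spine $P$, consisting of $P$ and the trails $T(e)$ of all arcs $e$ tied to $P$, over all cores. There is also one bundle for each untied arc $e$ of each $H_K$, consisting of $T(e)$ alone.
\end{definition}

The bundles partition $A$; we allow bundles with no arcs. Each arc $e$ of each $H_K$ belongs to a bundle, namely the one containing $T(e)$. By construction,
\begin{equation}\label{eq:distinct}
\text{distinct arcs of the same $H_K$ belong to distinct bundles.}
\end{equation}

\subsection{Joining a core to smaller vertices}\label{ssec:descend}

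The results of this section will be used to show that every colour class is strongly connected.

\begin{lemma}\label{lem:few}
Let $K$ be a core and let $v\in K$. Just before $K$ is processed, at most $k/2$ circuits of positive generation in the pool contain $v$.
\end{lemma}

\begin{proof}
Each such circuit is a block of a piece that contains $v$ and was cut at an earlier core $K'$. We bound the number of these pieces.

The cores $K$ and $K'$ were separated by a split of some set $U$. Since $K'$ was processed first, the small side $S$ satisfies $K\subseteq S$ and $K'\subseteq U\setminus S$. At the time of this split, fewer than $2\theta$ links of $H_U$ have one end in $S$ and the other in $U\setminus S$. Call these links \emph{crossing}.

A piece cut at $K'$ is a subtrail of a circuit that was in the pool at the time of the split. It has an end in $K'\subseteq U\setminus S$. If it contains $v\in S$, it therefore contains a crossing link as a subtrail. Pieces of circuits of the same generation are arc-disjoint, so by~\eqref{eq:gen} each crossing link lies in at most $L$ pieces. Thus each split accounts for at most $2\theta L$ of the pieces we are counting.

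The vertex $v$ is in the small side of at most $\log_2n\leq L$ splits. So there are at most $2\theta L^2$ pieces in all. By Lemma~\ref{lem:spine}(i), they have at most $12\theta L^3=k/2$ blocks containing $v$.
\end{proof}

Call an arc of $H_K$ \emph{descending} if its bundle contains a trail from $K$ to a vertex smaller than $\min K$, and also a trail from a vertex smaller than $\min K$ to $K$.

\begin{lemma}\label{lem:descend}
If $K$ is a core with $1\notin K$, then $H_K$ has at least $\theta$ descending arcs.
\end{lemma}

\begin{proof}
Let $v=\min K$ and consider the pool just before $K$ is processed. Each of the $k$ in-routes of $v$ ends in a circuit of the pool that contains $v$. If the route is not contained in that circuit, then it uses the arc preceding the circuit on its Mader trail. For each circuit, this happens for at most one route. By Lemma~\ref{lem:few}, one of the following two cases holds.

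\emph{Case 1: at least $k/4$ in-routes of $v$ are contained in circuits of the pool.} Let $R$ be one of them. It ends in $K$, so its first arc lies in an entry or a link $\pi$, and $R$ contains the last arc of $\pi$. Distinct routes thus give distinct entries or links, and hence distinct arcs $e$ of $H_K$. The piece $\pi$ contains the first vertex of $R$, which is smaller than $v$. By Lemma~\ref{lem:spine}(iii), the trail $T(e)$ passes through a vertex smaller than $v$. Both ends of $T(e)$ are in $K$, so $e$ is descending. This gives at least $k/4\geq\theta$ descending arcs.

\emph{Case 2: at least $k/4$ circuits of generation $0$ in the pool contain $v$.} By Lemma~\ref{lem:spine}(i), they hang on at least $k/(24L)\geq\theta$ different main spines. For each of these spines $P$, some arc $e$ of $H_K$ is tied to $P$. The trails $P$ and $T(e)$ share a vertex, namely the first vertex of the chosen circuit. Both ends of $P$ are smaller than $v$, and both ends of $T(e)$ are in $K$. Hence $e$ is descending.
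\end{proof}

\subsection{The effect of bundles on routes}\label{ssec:threat}

A route may meet very many bundles. We show that only $O(L)$ of them need to be considered individually, and that the others can be accounted for in the digraphs $H_K$.

Let $R$ be an in-route or an out-route. We say that $R$ \emph{straddles} a circuit $C$ if $R$ meets $C$ but does not contain it. In this case, the first and the last of the pieces of $C$ that meet $R$ are \emph{extreme} for $R$. Every other piece of $C$ that meets $R$ is a link contained in $R$, and we call it an \emph{internal link} of $R$.

\begin{definition}\label{def:threat}
A bundle \emph{threatens} $R$ if it contains a spine that meets $R$ and is either a main spine or the spine of a piece that is extreme for $R$.
\end{definition}

\begin{lemma}\label{lem:threat}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item Each route is threatened by at most $5L$ bundles.
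\item For each vertex $v\geq2$, each bundle threatens at most $91L^2$ in-routes of $v$ and at most $91L^2$ out-routes of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A route meets at most one main spine. A circuit straddled by a route contains its first or its last arc, so at most two circuits of each generation are straddled. Each of them has at most two extreme pieces. By~\eqref{eq:gen}, at most $4L+1\leq5L$ bundles threaten the route.

(ii) We treat in-routes; out-routes are symmetric. We first claim that the spine of any decomposed trail $T$ meets at most $7L$ in-routes of $v$. At most one such route continues beyond the end of $T$, since it must use the last arc of $T$. Any other ends in the block that follows the last spine arc it uses, and this block contains $v$. Distinct routes give distinct blocks, so there are at most $6L+1\leq7L$ routes, as claimed.

A bundle without a main spine consists of at most two spines, so it meets at most $14L$ in-routes of $v$. Now consider the bundle of a main spine $P$. At most $7L$ in-routes of $v$ meet $P$. Any other in-route of $v$ that meets this bundle lies inside a single circuit hanging on $P$, and this circuit contains $v$. There are at most $6L$ such circuits. Each of them contains at most two spines of the bundle, those of its entry and its exit. The total is at most $7L+6L\cdot14L\leq91L^2$.
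\end{proof}

\begin{lemma}\label{lem:cross}
Let $F$ be a union of bundles, none of which threatens the in-route $R$. Suppose that $X\subseteq V$ contains the last vertex of $R$ but not the first. Then at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item some arc of $R$ that is not in $F$ enters $X$;
\item for some core $K$, the route $R$ contains a link whose arc in $H_K$ enters $X\cap K$ and belongs to one of the bundles of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R^*$ be obtained from $R$ by deleting all circuits, of any generation, that are subtrails of $R$. Any two circuits are nested or arc-disjoint, and circuits are closed. So $R^*$ is a trail with the same ends as $R$.

Each arc of $R^*$ lies on a main spine or on the spine of a piece of some circuit $C$. In the latter case $R$ straddles $C$, since otherwise the arc would have been deleted. So the piece is extreme for $R$ or is an internal link of $R$. Arcs of $R$ on main spines or on spines of extreme pieces are not in $F$, because no bundle of $F$ threatens $R$.

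Consider an internal link, cut from a circuit $C$. All its blocks are deleted in forming $R^*$. No arc of its spine is deleted, because the only circuits containing such an arc are $C$ and the circuits containing $C$, and none of these is contained in $R$. So the spine of the link is a subtrail of $R^*$.

Thus $R^*$ is a concatenation of single arcs outside $F$ and spines of internal links. The first member of this concatenation that ends in $X$ starts outside $X$. If this member avoids $F$, then (i) holds. Otherwise it is the spine of a link that belongs to a bundle of $F$. Its ends lie in a core $K$, and (ii) holds.
\end{proof}

The same proof gives the analogous statement for out-routes and arcs leaving $X$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Give each bundle a colour from $[t]$, uniformly and independently at random. The arcs of $D$ and the arcs of the digraphs $H_K$ receive the colours of their bundles. Put $M=5kL/t$.

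\begin{lemma}\label{lem:colour}
With positive probability, the following statements hold for every colour~$c$.
\begin{enumerate}[label=(\roman*)]
\item For every core $K$ and every $\emptyset\neq Y\subsetneq K$, the number of arcs of $H_K$ of colour $c$ that enter $Y$ is at least $1$ and at most $2\din_{H_K}(Y)/t$. The same holds for the arcs that leave $Y$.
\item For every core $K$ with $1\notin K$, some descending arc of $H_K$ has colour $c$.
\item For every $v\geq2$, bundles of colour $c$ threaten at most $2M$ in-routes of $v$ and at most $2M$ out-routes of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:distinct}, the arcs of any one $H_K$ are coloured independently.

(i) By~\eqref{eq:core}, each set $Y$ satisfies $i\theta\leq\din_{H_K}(Y)<(i+1)\theta$ for some integer $i\geq1$. If $|K|\geq2$, the underlying multigraph of $H_K$ has edge-connectivity at least $2\theta$, and the cut of $Y$ has size $2\din_{H_K}(Y)\leq 2i\cdot2\theta$. By Theorem~\ref{thm:count}, the number of pairs $(K,Y)$ with a given $i$ is at most $2\sum_K|K|^{4i}\leq2n^{4i}$.

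The number of arcs of colour $c$ entering $Y$ is binomial with mean $\mu=\din_{H_K}(Y)/t$, and $\mu\geq50iL$ by~\eqref{eq:param}. It is zero with probability at most $e^{-\mu}$, and exceeds $2\mu$ with probability at most $e^{-\mu/3}$ by Theorem~\ref{thm:chernoff}. The arcs leaving $Y$ are those entering $K\setminus Y$. So (i) fails for some colour with probability at most
\[
t\sum_{i\geq1}2n^{4i}\cdot2e^{-16iL}\leq4\sum_{i\geq1}e^{-11iL}<\frac14 .
\]

(ii) By Lemma~\ref{lem:descend} and~\eqref{eq:param}, this fails with probability at most $nt\,e^{-\theta/t}\leq4^Le^{-50L}<1/4$.

(iii) Fix $v$ and $c$. For a bundle $B$, let $w_B$ be the number of in-routes of $v$ that it threatens, and let $Z$ be the sum of $w_B$ over the bundles of colour $c$. By Lemma~\ref{lem:threat}, we have $\mathbb EZ\leq M$ and $w_B\leq91L^2$. Since $M\geq6000L^5$ by~\eqref{eq:param}, Theorem~\ref{thm:chernoff} gives
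\[
\Pr(Z\geq2M)\leq\exp\left(-\frac{M}{273L^2}\right)\leq e^{-20L^3}.
\]
The same bound holds for out-routes. So (iii) fails with probability at most $2nt\,e^{-20L^3}<1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a colouring as in Lemma~\ref{lem:colour}, and let $D_c$ be the spanning subdigraph of $D$ formed by the arcs of colour $c$. The digraphs $D_1,\dots,D_t$ partition $A$.

We first show that each $D_c$ is strongly connected. By Lemma~\ref{lem:colour}(i), the arcs of $H_K$ of colour $c$ form a strongly connected digraph on $K$. Replacing each such arc $e$ by $T(e)$, we see that every core lies in a single strong component of $D_c$. If $1\notin K$, then by Lemma~\ref{lem:colour}(ii) the digraph $D_c$ has a trail from $K$ to a core with a smaller minimum, and a trail from such a core to $K$. By induction on $\min K$, every core lies in the strong component of the vertex $1$.

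Now let $F$ be the union of $j$ colour classes. We claim that
\begin{equation}\label{eq:goal}
\din_{D-F}(X)\geq k-\frac{14Lkj}{t}\qquad\text{whenever }\emptyset\neq X\subsetneq V.
\end{equation}
Since $14Lk/t\leq33600L^5$ by~\eqref{eq:param}, this proves the theorem. We may assume that $j\leq t/4$, as otherwise the right-hand side of~\eqref{eq:goal} is negative.

Suppose first that $1\notin X$. Put
\[
s=\sum_K\din_{H_K}(X\cap K),
\]
where the sum is over all cores. By Lemma~\ref{lem:colour}(i), at most $2js/t$ of the $s$ arcs counted here have one of the $j$ removed colours.

If $s\geq2k$, then at least $s/2\geq k$ of these arcs $e$ have other colours. Their trails $T(e)$ are arc-disjoint and avoid $F$, and each of them enters $X$. So $\din_{D-F}(X)\geq k$.

If $s<2k$, let $v=\min X$. The $k$ in-routes of $v$ start outside $X$ and end in $X$. By Lemma~\ref{lem:colour}(iii), at most $2Mj$ of them are threatened by bundles of the removed colours. Apply Lemma~\ref{lem:cross} to the others. Since the routes are arc-disjoint, no link lies in two of them. So at most $2js/t\leq4kj/t$ of them satisfy alternative (ii) of that lemma. Each remaining route contains an arc of $D-F$ that enters $X$. Therefore
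\[
\din_{D-F}(X)\geq k-2Mj-\frac{4kj}{t}=k-\frac{(10L+4)kj}{t}\geq k-\frac{14Lkj}{t}.
\]

Finally, if $1\in X$, then $\din_{D-F}(X)=\dout_{D-F}(V\setminus X)$. The same argument applies to the arcs leaving $V\setminus X$, using the out-routes of its smallest vertex. This proves~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Since $L=O(\log m)$, we may assume that $C\log^5m\geq33600L^5$.

(a) If $k<1200L^4$, the claimed connectivity is negative and we may take $D$ itself. Otherwise, take one of the subdigraphs given by Theorem~\ref{thm:main}. A strongly connected spanning subdigraph contains an out-arborescence and an in-arborescence rooted at any vertex.

(b) For $q=0$ this is Theorem~\ref{thm:edmonds}. For $q\geq1$, the hypothesis implies that $q\leq\lfloor k/(1200L^4)\rfloor$. Take $q$ of the subdigraphs given by Theorem~\ref{thm:main}, and choose in each of them an in-arborescence with the required root. Removing these subdigraphs leaves a $p$-arc-strong digraph, to which we apply Theorem~\ref{thm:edmonds}.

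(c) We may assume that $D$ has a dicut, so that $k\leq m$. Let $D'$ consist of the arcs of $F$ together with $k$ reversed copies of every arc of $D$. It has at most $2m^2$ arcs. Let $\emptyset\neq X\subsetneq V(D)$. If an arc of $D$ leaves $X$, then $k$ reversed copies enter $X$. Otherwise, the arcs of $D'$ entering $X$ are exactly the arcs of $F$ in the dicut entering $X$. So $D'$ is $k$-arc-strong. Apply (a) to $D'$, and let $J$ be the set of arcs of $F$ in the removed subdigraph. The description of the arcs entering $X$ in the second case shows that $J$ has the required properties, after increasing $C$.
\end{proof}

We finish with the example announced in the introduction. It shows that Corollary~\ref{cor:main}(a) cannot be deduced from a directed analogue of the thin tree theorem.

\begin{proposition}\label{prop:thin}
For all positive integers $k$ and $b$, there is a $k$-arc-strong digraph with a vertex $r$ such that, for every out-arborescence $T$ rooted at $r$, some vertex set is left by exactly $b+k$ arcs, at least $b$ of which belong to $T$.
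\end{proposition}

\begin{proof}
Take vertices $r$ and $z$, joined by $k$ internally disjoint directed paths
\[
P_i=r\,x_{i,1}\,y_{i,1}\,x_{i,2}\,y_{i,2}\dots x_{i,b}\,y_{i,b}\,z\qquad(i\in[k]).
\]
Add $k$ parallel arcs from $z$ to every other vertex, from each $y_{i,h}$ to $r$, and from each $x_{i,h}$ to $x_{i,h-1}$, where $x_{i,0}=r$. There are $k$ arc-disjoint paths from $r$ to $z$, from $z$ to any other vertex, and from any other vertex to $r$. So the digraph is $k$-arc-strong.

Every added arc starts at $z$ or goes back along one of the paths $P_i$. Hence $P_1,\dots,P_k$ are the only paths from $r$ to $z$, and $T$ contains some $P_i$. The arcs leaving $\{x_{i,1},\dots,x_{i,b}\}$ are $b$ arcs of $P_i$ and the $k$ arcs from $x_{i,1}$ to $r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACZ} A.~Abdi, G.~Cornu\'ejols and M.~Zlatin, \emph{On packing dijoins in digraphs and weighted digraphs}, arXiv:2202.00392.

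\bibitem{BJLW} J.~Bang-Jensen, Y.~Jian, Y.~Lu and Y.~Wang, \emph{Arc-disjoint in- and out-branchings with prescribed roots}, arXiv:2612.48751.

\bibitem{DP} D.~P.~Dubhashi and A.~Panconesi, \emph{Concentration of measure for the analysis of randomized algorithms}, Cambridge University Press, 2009.

\bibitem{Edmonds} J.~Edmonds, \emph{Edge-disjoint branchings}, Combinatorial Algorithms (R.~Rustin, ed.), Algorithmics Press, New York, 1973, pp.~91--96.

\bibitem{Frank} A.~Frank, \emph{On disjoint trees and arborescences}, Algebraic Methods in Graph Theory, Colloq. Math. Soc. J\'anos Bolyai, vol.~25, North-Holland, 1981, pp.~159--169.

\bibitem{GPS} P.~Gao, X.~P\'erez-Gim\'enez and C.~M.~Sato, \emph{Arboricity and spanning-tree packing in random graphs}, Random Structures Algorithms \textbf{52} (2018), 495--535.

\bibitem{HPS} C.~Hoppen, R.~F.~Parente and C.~M.~Sato, \emph{Packing arborescences in random digraphs}, arXiv preprint, 2016.

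\bibitem{Karger} D.~R.~Karger, \emph{Random sampling in cut, flow, and network design problems}, Math. Oper. Res. \textbf{24} (1999), 383--413.

\bibitem{KS} D.~R.~Karger and C.~Stein, \emph{A new approach to the minimum cut problem}, J. ACM \textbf{43} (1996), 601--640.

\bibitem{KOY} N.~Klein, N.~Olver and Z.~S.~Yeoh, \emph{Removing spanning trees better than Nash-Williams}, arXiv:2612.02321.

\bibitem{Mader81} W.~Mader, \emph{On a property of $n$-edge-connected digraphs}, Combinatorica \textbf{1} (1981), 385--386.

\bibitem{Mader82} W.~Mader, \emph{Konstruktion aller $n$-fach kantenzusammenh\"angenden Digraphen}, European J. Combin. \textbf{3} (1982), 63--67.

\bibitem{NW} C.~St.~J.~A.~Nash-Williams, \emph{Edge-disjoint spanning trees of finite graphs}, J. London Math. Soc. \textbf{36} (1961), 445--450.

\bibitem{OpenAI} OpenAI, \emph{The strong thin tree conjecture}, preprint, 2026, \texttt{github.com/openai/math}.

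\bibitem{Pritchard} D.~Pritchard, \emph{$k$-edge-connectivity: approximation and LP relaxation}, Approximation and Online Algorithms (WAOA 2010), Lecture Notes in Comput. Sci., vol.~6534, Springer, 2011, pp.~225--236.

\bibitem{Schrijver} A.~Schrijver, \emph{A counterexample to a conjecture of Edmonds and Giles}, Discrete Math. \textbf{32} (1980), 213--214.

\bibitem{Thomassen} C.~Thomassen, \emph{Configurations in graphs of large minimum degree, connectivity, or chromatic number}, Ann. New York Acad. Sci. \textbf{555} (1989), 402--412.

\bibitem{Tutte} W.~T.~Tutte, \emph{On the problem of decomposing a graph into $n$ connected factors}, J. London Math. Soc. \textbf{36} (1961), 221--230.

\end{thebibliography}
\end{document}
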